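# The converse of Krein's theorem, and Volterra perturbations of selfadjoint operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the nonzero eigenvalues of the real parts of Volterra operators whose imaginary part has finite rank or belongs to a Schatten class $S_p$, $0<p\le1$. The case $p=1$ is the converse of a theorem of M. G. Krein and answers a question of Matsaev and Sodin. We also describe the compact selfadjoint operators that become Volterra after a perturbation of finite rank or of class $S_p$, $p<1$, and we determine the least rank needed to within one.

## 1. Introduction

A *Volterra operator* is a compact operator with spectrum $\{0\}$. Hilbert spaces are complex and separable, and $S_0$ denotes the finite rank operators. For $T\in S_2$ with nonzero eigenvalues $s_k$, counted with multiplicity, put
$$\Pi_T(z)=\prod_k(1-zs_k)e^{zs_k}.$$
An entire function $F$ is of *Cartwright class* if it has exponential type and $\int_{\mathbb R}\log^+|F|\,\frac{dx}{1+x^2}<\infty$.

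### Known results

The basic restriction on the real part of a Volterra operator is due to Sakhnovich and Krein [GK1, Ch. IV; GK2, Ch. I]. We state it in the form given by Matsaev and Sodin [MS, Theorem 2].

**Theorem K.** *Let $V$ be Volterra, $\operatorname{Im}V\in S_1$ and $G=\operatorname{Re}V$. Then $\|G\|_2=\|\operatorname{Im}V\|_2$, the function $\Pi_G$ is of Cartwright class, and*
$$B(\Pi_G):=\frac1\pi\int_{\mathbb R}\log^-|\Pi_G(x)|\,\frac{dx}{x^2}\le\|\operatorname{Im}V\|_1 .$$

Matsaev and Sodin [MS, §1] asked whether every genus one canonical product of Cartwright class with real zeros arises in this way. To our knowledge this question has remained open. For imaginary parts of finite rank, partial results are in [GK1, Ch. IV, §10].

Baranov and Yakubovich [BY] solved the perturbation problem in rank one. A compact selfadjoint operator with simple spectrum $\{s_k\}$ has a Volterra rank one perturbation if and only if the points $t_k=1/s_k$ are the zeros of a Cartwright function $F$ with $\sum t_k^{-2}|F'(t_k)|^{-1}<\infty$. Baranov [Ba] obtained an analogue for normal operators, again in rank one.

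### New results

Let $F$ be a Cartwright function with real zeros and $F(0)=1$. Put
$$m_n(F)=\int_{\{x\in\mathbb R:\ |F(x)|<e^{-n}\}}\frac{dx}{x^2},\qquad n\ge1,$$
and consider the conditions
$$(C_p)\quad \sum_n m_n(F)^p<\infty\quad(0<p\le1),\qquad\quad (C_0)\quad m_n(F)=O(e^{-\varepsilon n})\text{ for some }\varepsilon>0 .$$
Condition $(C_1)$ always holds. Condition $(C_0)$ means that $|F|^{-\varepsilon}\in L^1(\frac{dx}{1+x^2})$ for some $\varepsilon>0$.

**Theorem A.** *Let $0\le p\le1$. A sequence $(s_k)$ of nonzero real numbers is the sequence of nonzero eigenvalues of $\operatorname{Re}V$, for some Volterra operator $V$ with $\operatorname{Im}V\in S_p$, if and only if $\sum s_k^2<\infty$ and the product $\Pi(z)=\prod(1-zs_k)e^{zs_k}$ is of Cartwright class and satisfies $(C_p)$. For $p=1$ one can achieve*
$$B(\Pi)\le\|\operatorname{Im}V\|_1\le4B(\Pi).$$

Thus the answer to the Matsaev–Sodin question is yes. As in that question, the kernel of $\operatorname{Re}V$ is not prescribed.

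Call a compact selfadjoint $G$ a *Cartwright operator* if the reciprocals of its nonzero eigenvalues are, with multiplicities, the zeros of a Cartwright function. Exactly one such function $F_G$ is real on $\mathbb R$ and has $F_G(0)=1$.

**Theorem B.** *Let $0\le p<1$ and let $G$ be compact and selfadjoint. There is $K\in S_p$ such that $G+K$ is Volterra if and only if $G$ is a Cartwright operator and $F_G$ satisfies $(C_p)$.*

**Theorem C.** *Let $G\neq0$ be a Cartwright operator and let*
$$\gamma=\inf\Big\{a>0:\ \int_{\mathbb R}|F_G(x)|^{-1/a}\frac{dx}{1+x^2}<\infty\Big\}$$
*be finite. The least rank $N$ of an operator $K$ such that $G+K$ is Volterra satisfies $\gamma\le N\le\lfloor\gamma\rfloor+1$. In particular, $N=\lceil\gamma\rceil$ if $\gamma$ is not an integer.*

Both bounds are attained. The functions $\cos\pi z$ and $\sin\pi z/(\pi z)$ have $\gamma=1$, and by [BY] rank one suffices only for the first.

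As another example, take the eigenvalues $\pm(k+a)^{-1}$, $k\ge0$, for which rank one suffices exactly when $a<1$ [BY]. Here $|F_G(x)|\asymp |x|^{1-2a}|\sin\pi(|x|-a)|$ for large $|x|$. So $N=\lfloor2a\rfloor$ when $a>1$ and $2a\notin\mathbb Z$.

Section 3 proves Theorem A for $p=1$. Sections 4 and 5 prove Theorems B and C. For the rest of Theorem A, the real part of the perturbation must be removed. Section 6 reduces it to rank two by a random substitution, and Section 7 removes what remains. An independent appendix concerns $p>1$.

## 2. Preliminaries

**Cartwright functions** [L, Lectures 16–17]. By a theorem of Krein, an entire function is of Cartwright class if and only if it is of bounded type in both half-planes. If $G$ is a Cartwright operator, then $\#\{k:|s_k|>t\}=O(1/t)$ and
$$F_G(z)=e^{bz}\Pi_G(z),\qquad b=-\lim_{t\to0}\sum_{|s_k|>t}s_k .$$
The positive zeros and the negative zeros of $F_G$ each have density $\sigma/\pi$, where $\sigma$ is the type. We write
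$$D(\lambda)=D_G(\lambda)=F_G(1/\lambda),\qquad u=\log|D|.$$
Then $m_n(F_G)=|\{\lambda\in\mathbb R:u(\lambda)<-n\}|$. With $P$ denoting the Poisson integral,
$$u(\lambda)=P[u](\lambda)+\sigma|\operatorname{Im}(1/\lambda)|.\tag{1}$$

**Perturbation determinants** [GK1, Ch. IV]. If $T\in S_2$ and $T'-T\in S_1$, then
$$\Delta_{T'/T}(\lambda):=\det\big[(T'-\lambda)(T-\lambda)^{-1}\big]=e^{-\operatorname{tr}(T'-T)/\lambda}\,\frac{\Pi_{T'}(1/\lambda)}{\Pi_T(1/\lambda)}.\tag{2}$$
We write $ab^*$ for the operator $\langle\cdot,b\rangle a$.

**Counting functions.** For compact selfadjoint $G$, put $\nu_G(t)=\#\{s_k>t\}$ for $t>0$ and $\nu_G(t)=-\#\{s_k<t\}$ for $t<0$. Up to null sets, the *counting functions* are exactly the integer-valued functions that are nonincreasing on each half-line and vanish near $\pm\infty$. For $G\in S_2$,
$$\log\Pi_G(1/\lambda)=\int\nu_G(t)\Big(\frac1{t-\lambda}+\frac1\lambda\Big)dt.\tag{3}$$
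For selfadjoint $R\in S_1$, the spectral shift function [Y, Ch. 8] is $\xi=\nu_{G+R}-\nu_G$, and $\Delta_{(G+R)/G}(\lambda)=\exp\int\frac{\xi(t)\,dt}{t-\lambda}$. If $R=cc^*$, then $\xi$ is the indicator of a set of measure $\|c\|^2$.

**The Hilbert transform.** Let $\mathsf Hg(x)=\frac1\pi\,\mathrm{p.v.}\!\int\frac{g(t)\,dt}{x-t}$. For $0<p<1$, let $\Lambda=L^{1/p,1}(\mathbb R)\subset L^{1/p}(\mathbb R)$ be the Lorentz space with norm
$$\|g\|_\Lambda=\int_0^\infty|\{|g|>t\}|^p\,dt .$$
It is a Banach space on which $\mathsf H$ is bounded [BS]. By Zygmund's inequality [Z, Ch. VII], if $g$ is real, $|g|\le1$ and $\|g\|_{L^q}\le M$ with $1<q<\infty$, then
$$\int e^{a|\mathsf Hg|}\frac{dx}{1+x^2}\le C(a,q,M),\qquad 0<a<\pi/2.\tag{4}$$

**Lemma 1.** *Let $0<p<1$ and let $G$ be compact and selfadjoint.*

(a) *If $R=R^*\in S_p$, then $\|\nu_{G+R}-\nu_G\|_\Lambda\le\|R\|_p^p$. If $G$ is a Cartwright operator, so is $G+R$, and $D_{G+R}=D_G\,\Delta_{(G+R)/G}$.*

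(b) *Let $\dim\ker G=\infty$, and let $\nu'$ be a counting function with $\xi=\nu'-\nu_G\in\Lambda$. Then $\nu'=\nu_{G+R}$ for a selfadjoint $R$ with $\|R\|_p^p\le2\|\xi\|_\Lambda$.*

*Proof.* (a) Add the rank one terms of $R$ one at a time and use the triangle inequality. The Cauchy integral of the spectral shift function then lies in $H^{1/p}$, so the determinant is of bounded type. Now use (2) and Krein's criterion.

(b) First let $\xi=1_E$. The Herglotz function $\exp\int_E\frac{dt}{t-\lambda}$ equals $1+\int\frac{dq(t)}{t-\lambda}$, where $q\ge0$ has mass $|E|$. The measure $q$ is carried by $0$ and the left endpoints of the components of $E$. At a nonzero left endpoint $\nu_G$ must jump down, so that point is an eigenvalue of $G$. Hence $q$ is the spectral measure of some vector $c$, and $R=cc^*$ works. The case $\xi=-1_E$ is symmetric.

In general, each function $\nu_G+\max(-j,\min(\xi,k))$, with integers $j,k\ge0$, is a counting function. So we may add the indicators of the sets $\{\xi\ge k\}$ and subtract those of the sets $\{\xi\le-k\}$ one at a time. The kernel stays infinite-dimensional at each step. The resulting series of rank one operators converges in $S_p$ and has the stated bound. ∎

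## 3. Proof of Theorem A for $p=1$

Necessity and the lower bound are Theorem K. Suppose that $\Pi$ is of Cartwright class.

Index the eigenvalues by $k\in\mathbb Z+\frac12$ so that $s_{1/2}\ge s_{3/2}\ge\dots\ge0$ and $s_{-1/2}\le s_{-3/2}\le\dots\le0$, adding zeros if necessary. We use the classical convolution operator (cf. [GK2]) on $L^2(0,1)$:
$$Vf(x)=2\int_0^x\kappa(x-y)f(y)\,dy,\qquad \kappa(x)=\sum_ks_ke^{2\pi ikx}.$$
It is Volterra. Its real part has kernel $\kappa(x-y)$, and hence eigenvalues $s_k$.

The imaginary part has kernel $-i\operatorname{sgn}(x-y)\kappa(x-y)$. Since $\kappa(x-1)=-\kappa(x)$, this is a 1-periodic convolution kernel. Its eigenvalues are
$$h_m=-i\int_0^1\kappa(x)e^{-2\pi imx}dx=\frac1\pi\sum_k\frac{s_k}{k-m},\qquad m\in\mathbb Z.$$
We must show that $\sum|h_m|\le4B(\Pi)$. The argument is a discrete relative of the method of logarithmic determinants in [MOS].

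Define
$$\Phi(x+iy)=\operatorname{Re}\sum_{j\ge0}\Big(\frac1{j+\frac12}-\frac1{j+\frac12+|x|+iy}\Big).$$
This function is Lipschitz, and $0\le\Phi(\zeta)\le C\log(2+|\zeta|)$. It is even in $x$ and harmonic for $x\ne0$, and $\partial_x\Phi(0^++iy)=\pi^2/(2\cosh^2\pi y)>0$. So $\Phi$ is subharmonic. For integers $m$,
$$\Phi(m+1)-\Phi(m)=\frac1{m+\frac12},\qquad \Phi(m+iy)-\Phi(m)=\sum_{j\ge|m|}\frac{y^2}{(j+\frac12)\big((j+\frac12)^2+y^2\big)}\ge0.\tag{5}$$
Summing the second formula over $m$ gives
$$\sum_{m\in\mathbb Z}\big(\Phi(m+iy)-\Phi(m)\big)=\sum_{j\ge0}\frac{2y^2}{(j+\frac12)^2+y^2}=\pi y\tanh\pi y\le\pi|y|.\tag{6}$$

Let $\nu$ be the counting function of $(s_k)$, and consider $g(\lambda)=\log\Pi(1/\lambda)$ in the upper half-plane. By (3), it has boundary values $u+i\pi\nu$ and is $O(|\lambda|^{-2})$ at infinity. By (1), it is a difference of two functions with positive real part, so it is in the Smirnov class. Therefore the subharmonic function
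$$w_m=\Phi\Big(\frac g{\pi i}-m\Big)-\Phi(-m)$$
is majorized by a Poisson integral, and hence $w_m\le P[w_m]$. Also $w_m=O(|\lambda|^{-2})$ at infinity. Evaluating at $\lambda=iy$, multiplying by $y$ and letting $y\to\infty$, we get $\int_{\mathbb R}w_m\ge0$.

By the first formula in (5),
$$\int_{\mathbb R}\big(\Phi(\nu-m)-\Phi(-m)\big)d\lambda=\sum_k\frac{s_k}{k-m}=\pi h_m .$$
Consequently
$$-\pi h_m\le\int_{\mathbb R}\big(\Phi(\nu-m-iu/\pi)-\Phi(\nu-m)\big)d\lambda .$$
Since $\nu$ takes integer values, the integrand is nonnegative, and (6) gives $\pi\sum h_m^-\le\int_{\mathbb R}|u|$. The same limit $y\to\infty$ in (1) gives $\int_{\mathbb R}u=-\pi\sigma$. Hence
$$\sum_m h_m^-\le2B(\Pi)-\sigma .$$

Finally, $ks_k\to\sigma/\pi$ as $|k|\to\infty$. By partial fractions,
$$\sum_m\frac{\tau^2h_m}{m^2+\tau^2}=\tau\coth(\pi\tau)\sum_k\frac{ks_k}{k^2+\tau^2}\longrightarrow\sigma\qquad(\tau\to\infty).$$
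Monotone convergence gives $\sum h_m^+=\sum h_m^-+\sigma$. Thus $\|\operatorname{Im}V\|_1\le4B(\Pi)-\sigma$. ∎

## 4. Perturbations of finite rank

For a Cartwright operator put
$$J_n(G)=\int_{\mathbb R}|D_G(\lambda)|^{-1/n}\frac{d\lambda}{1+\lambda^2}=\int_{\mathbb R}|F_G(x)|^{-1/n}\frac{dx}{1+x^2}.$$

**Proposition 2.** *Let $n\ge2$ and $J_n(G)<\infty$. Then $G+K$ is Volterra for some $K$ that is the sum of a positive operator of rank at most $n-1$ and an operator of rank at most one. The norms of both summands are bounded in terms of $n$ and upper bounds for $\|G\|$ and $J_n(G)$.*

*Proof.* We may assume $G\neq0$. Write $\lambda=\tan\tau$ with $\tau\in\mathbb R/\pi\mathbb Z$, and put $\varphi=|D|^{-1/n}$. The point $0$ and the eigenvalues divide this circle into open arcs $I$. Let $w_I=\int_I\varphi\,d\tau$, so that $\sum w_I=J_n(G)$. For $\tau\in\overline I$, let $d(\tau)$ be the distance along $I$ to the nearest *nonzero* endpoint of $I$.

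The function $\log|F_G|$ is concave on every real interval free of zeros. On an unbounded such interval it is nondecreasing towards infinity, since otherwise its logarithmic integral would diverge. So $\varphi\ge\varphi(\tau)$ on an arc joining $\tau$ to a nonzero endpoint of $I$. This gives
$$\varphi(\tau)\le w_I/d(\tau).\tag{7}$$

For each distinct nonzero eigenvalue $s=\tan\tau_s$, choose a unit eigenvector $e_s$. Put $q_s=(1+s^2)(w_I+w_{I'})$, where $I,I'$ are the arcs adjacent to $s$. Define
$$c=\sum_s\sqrt{q_s}\,e_s,\qquad G'=G+cc^*,\qquad\Delta=\Delta_{G'/G}=1+\sum_s\frac{q_s}{s-\lambda}.$$
Then $\|c\|^2\le2(1+\|G\|^2)J_n(G)$, and $D_{G'}=D\Delta$ by Lemma 1. On $I$,
$$\frac{d\Delta}{d\tau}=\sum_s\frac{q_s}{(1+s^2)\sin^2(\tau-\tau_s)}\ge\frac{w_I}{d(\tau)^2}.\tag{8}$$

*The case $n\ge3$.* We show that $J_{n-1}(G')\le9J_n(G)$. By induction, this reduces the proposition to $n=2$.

Let $\tau_0$ be the zero of $\Delta$ in $I$. If there is none, then $0$ is an endpoint of $I$, and we let $\tau_0$ be that endpoint. Put $h=|\tau-\tau_0|$ and $d=d(\tau)$. Since $d(\cdot)$ is 1-Lipschitz, (8) gives
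$$|\Delta(\tau)|\ge w_I\int_0^h\frac{dt}{(d+t)^2}=\frac{w_Ih}{d(d+h)}.$$
Let $\beta=1/(n-1)\le\frac12$. By (7),
$$|D\Delta|^{-\beta}=\varphi\,(\varphi/|\Delta|)^\beta\le\varphi\,(1+d/h)^\beta.$$
The set where $d\le2h$ contributes at most $3w_I$ to the integral over $I$. Where $d>2h$, the number $d_0=d(\tau_0)$ satisfies $h<d_0<\frac32d$. There, by (7), the integrand is at most $\frac32w_Id_0^{\beta-1}h^{-\beta}$, so this set contributes at most $6w_I$. Summing over $I$ proves the claim.

*The case $n=2$.* Since $J_2(G)<\infty$, the zeros of $D$ are simple, and they are cancelled by the poles of $\Delta$. So the zeros $s_k'$ of $D_{G'}$ are those of $\Delta$. They are simple, with at most one in each arc. At such a zero, (7) and (8) give $|dD_{G'}/d\tau|\ge1/w_I$. Hence the residues $c_k$ of $1/D_{G'}$ satisfy
$$\sum|c_k|\le(1+\|G'\|^2)J_2(G).$$
For a real Cartwright function with simple real zeros, summability of these residues implies the expansion
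$$\frac1{D_{G'}(\lambda)}=1+\sum_k\frac{c_k}{\lambda-s_k'}$$
by [BY, Lemma 5.1]. Let $e_k$ be the corresponding unit eigenvectors of $G'$. Put $a=\sum|c_k|^{-1/2}c_ke_k$ and $b=\sum|c_k|^{1/2}e_k$. Then $\Delta_{(G'-ab^*)/G'}=1/D_{G'}$. By (2), $G'-ab^*$ has no nonzero eigenvalues. ∎

## 5. Proof of Theorems B and C

**Proposition 3.** *Let $0<p<1$, and let $G$ be a Cartwright operator with $\dim\ker G=\infty$ and $v:=(u^--2)_+\in\Lambda$. Then $G+K$ is Volterra for some $K\in S_p$. The quantity $\|K\|_p$ is bounded in terms of $p$ and upper bounds for $\|G\|$ and $\|v\|_\Lambda$.*

*Proof.* The function $v$ has compact support. Put $U=u+P[v]$ in both half-planes. By (1), $U$ extends continuously to $\mathbb C\setminus\{0\}$. It majorizes the subharmonic function $\max(u,-2)$ and equals it on $\mathbb R\setminus\{0\}$. So $U$ satisfies the sub-mean inequality at nonzero real points, and is subharmonic in $\mathbb C\setminus\{0\}$.

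A harmonic conjugate of $U$ in the upper half-plane has boundary values $\pi\nu_1$, where
$$\nu_1=\nu_G+\pi^{-1}\mathsf Hv .$$
By the Cauchy–Riemann equations, the Riesz measure of $U$ is $-d\nu_1$. Hence $\nu_1$ is nonincreasing on each half-line. It also tends to $0$ at $\pm\infty$. Rounding $\nu_1$ towards zero therefore gives a counting function $\nu_2$.

The function $\xi=\nu_2-\nu_G$ satisfies $|\xi|\le\pi^{-1}|\mathsf Hv|+1_{[-\|G\|,\|G\|]}$, so $\xi\in\Lambda$. Lemma 1 gives a selfadjoint $R\in S_p$ with $\nu_{G+R}=\nu_2$.

The rounding error $g=\nu_1-\nu_2=\pi^{-1}\mathsf Hv-\xi$ lies in $\Lambda$, and $|g|\le1$. On $\mathbb R$,
$$\log|D_{G+R}|=u-\pi\mathsf H\xi=u+v+\pi\mathsf Hg\ge-2-\pi|\mathsf Hg| .$$
By (4), $J_3(G+R)<\infty$. Now apply Proposition 2. All the bounds depend only on the stated quantities. ∎

**Sufficiency.** Proposition 2 gives sufficiency in Theorem B for $p=0$. It also gives the upper bound in Theorem C, since $\gamma\ge1$.

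Let $0<p<1$. If $G$ has finite rank, take $K=-G$. Otherwise a sparse subsequence of eigenvalues gives an infinite-dimensional direct summand of $G$ that lies in $S_p$. So $G$ differs by an $S_p$ operator from a unitary copy of $G\oplus0$ with infinite-dimensional kernel. Condition $(C_p)$ gives $v\in\Lambda$, and Proposition 3 applies.

**Necessity.** Let $V=G+K$ be Volterra, with $K\in S_p$ and $p<1$. By Theorem K and Lemma 1(a), $G=\operatorname{Re}V-\operatorname{Re}K$ is a Cartwright operator. By that lemma and (2), for real $\lambda$ outside the spectrum of $G$,
$$|D_G(\lambda)|^{-1}=\big|\det\big(I+K(G-\lambda)^{-1}\big)\big|.\tag{9}$$

If $K$ has rank $n$, the right side is the modulus of an $n\times n$ determinant whose entries are constants plus Cauchy transforms of finite measures. By Kolmogorov's weak type inequality, $|D_G|^{-1/n}$ lies in weak $L^1(\frac{d\lambda}{1+\lambda^2})$. This gives $(C_0)$ and $\gamma\le n$.

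For $0<p<1$, put $Q=|\operatorname{Re}K|+|\operatorname{Im}K|\in S_p$. Then $K=Q^{1/2}ZQ^{1/2}$ with $\|Z\|\le2$. Let $N_t(\lambda)$ be the number of singular values of $Q^{1/2}(G-\lambda)^{-1}Q^{1/2}$ that exceed $t$. By the Birman–Schwinger principle, $N_t=\nu_{G+Q/t}-\nu_{G-Q/t}$ almost everywhere. So Lemma 1(a) gives $\|N_t\|_\Lambda\le2t^{-p}\|Q\|_p^p$. By (9) and Weyl's inequality,
$$u^-(\lambda)\le\int_0^\infty N_t(\lambda)\frac{2\,dt}{1+2t}.$$
Since $\int_0^\infty t^{-p}(1+2t)^{-1}dt<\infty$, Minkowski's inequality gives $u^-\in\Lambda$. This implies $(C_p)$. Theorems B and C are proved. ∎

## 6. Making a perturbation almost imaginary

We replace each real coefficient of the perturbation by a random imaginary one. Heavy tails prevent the negative moments of the determinant from increasing.

**Lemma 4.** *Let $0<p<1$. There are $0<\alpha\le\min(p,\frac12)$ and a real random variable $\theta$ with a density such that $\mathbb E|\theta|^p<\infty$ and*
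$$\mathbb E|a+\theta b|^{-\alpha}\le(|a|+|b|)^{-\alpha}\qquad\text{for all }a,b\in\mathbb C.$$

*Proof.* Fix $p<q<1$. Let $\zeta$ have density $\frac q2|t|^{-1-q}$ on $|t|\ge1$. For complex $w$ with $0<|w|\le4$, put $X=\log|1+\zeta w|$. By symmetry,
$$\mathbb EX=\tfrac12\mathbb E\log|1-\zeta^2w^2|\ge\frac q2|w|^q\int_{|w|}^\infty\frac{\log|1-t^2|}{t^{1+q}}\,dt\ge c|w|^q .$$
Indeed, as a function of its lower limit, the integral equals $\frac\pi q\cot\frac{\pi q}2>0$ at $0$, increases on $[0,\sqrt2]$, and is positive afterwards.

The same change of variable gives $\mathbb E\big(X^2e^{q|X|/2}\big)\le C|w|^q$, because the resulting integral over $\mathbb R$ is bounded uniformly in $\arg w$. Hence, for sufficiently small $\alpha$ and $\varepsilon\le\frac12$,
$$\mathbb Ee^{-\alpha X}\le1-\alpha c|w|^q+C\alpha^2|w|^q\le e^{-\alpha c|w|^q/2}\le(1+\varepsilon|w|)^{-\alpha}.$$
For $|w|\ge4$ we always have $|1+\zeta w|\ge1+|w|/2$. So $\theta=\zeta/\varepsilon$ works. ∎

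**Proposition 5.** *Let $0<p<1$. Let $G$ be selfadjoint and $V=G+K$ Volterra, with $\|K\|_p\le M$. After adding a finite-dimensional summand to the space, there is a Volterra operator $V'$ with*
$$\operatorname{Im}V'\in S_p,\qquad\operatorname{Re}V'=(G\oplus0)-\operatorname{Re}(ab^*),\qquad\|a\|\,\|b\|\le C(p,M).$$

*Proof.* Constants depend only on $p$ and $M$. All variables denoted by $\theta$ are independent copies of the one in Lemma 4. Put $L=2/\alpha\ge4$ and fix an integer $m\ge2L/\alpha$. Add $\mathbb C^m$ to the space and extend $V$ by zero. Theorem K gives $\|V\|_2\le C$.

*Step 1: the substitution.* Write $\operatorname{Re}K=\sum\kappa_jP_j$ with mutually orthogonal rank one projections $P_j$. Put
$$T=\Big(G+i\operatorname{Im}K+i\sum_j\theta_j\kappa_jP_j\Big)\oplus\operatorname{diag}(i\theta_1',\dots,i\theta_m'),\qquad f(z)=\Delta_{T/V}(1/z).$$
Then $\operatorname{Re}T=G\oplus0$.

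The perturbation determinant of $V+\sum_{j\le N}(\omega_j-1)\kappa_jP_j$ relative to $V$ is affine in each $\omega_j$, and equals $1$ when all $\omega_j=1$. Lemma 4 gives $\mathbb E|a+i\theta b|^{-\alpha}\le|a+b|^{-\alpha}$. Apply this to one variable at a time, use Fatou's lemma, and include the $m$ extra factors. We obtain
$$\mathbb E|f(z)|^{-\alpha}\le(1+|z|)^{-m\alpha},\qquad z\in\mathbb C.$$
By Markov's inequality we can fix a realization with
$$\|T-V\|_p\le C,\qquad\int_{\mathbb C}|f(z)|^{-\alpha}(1+|z|)^{m\alpha-3}\,dx\,dy\le C.\tag{10}$$
Let $\lambda_k$ be the nonzero eigenvalues of $T$. By (2),
$$f(z)=e^{cz}\prod_k(1-z\lambda_k)e^{z\lambda_k},\qquad|c|+\sum|\lambda_k|^2\le C .$$

*Step 2: a pointwise bound.* Put $\delta_k=|\lambda_k|^L$, so that $\sum\delta_k^\alpha\le C$. Define
$$\Psi(z)=|e^{cz}|\prod_k\big(|1-z\lambda_k|+\delta_k|z|\big)|e^{z\lambda_k}| .$$
We claim that $\Psi\ge1/C$ on $\mathbb C$.

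There is $r_0=r_0(p,M)>0$ such that $\Psi\ge|f|\ge\frac12$ for $|z|\le r_0$. For $|z|\ge r_0$ put $\eta=\varepsilon|z|^{2-L}$. Here $\varepsilon\le2^{1-L}$ is a constant so small that $\eta\le|z|/2$ and $\eta|z|\le1$. Let $|z'-z|\le\eta$, and compare the factors of $f(z')$ with those of $\Psi(z)$.

- If $|z\lambda_k|\ge\frac12$, then $\eta|\lambda_k|\le\delta_k|z|$, so $|1-z'\lambda_k|\le|1-z\lambda_k|+\delta_k|z|$. The exponent $z\lambda_k$ changes by at most $2\eta|z||\lambda_k|^2$.
- If $|z\lambda_k|<\frac12$, then $\log[(1-z\lambda_k)e^{z\lambda_k}]$ changes by at most $6\eta|z||\lambda_k|^2$.

Hence $|f(z')|\le C\Psi(z)$. Integrating over $z'$ and using (10),
$$\Psi(z)^{-\alpha}\le C\eta^{-2}|z|^{3-m\alpha}\le C|z|^{2L-1-m\alpha}\le C.$$

*Step 3: separating the eigenvalues.* The closed span of the root vectors of $T$ for nonzero eigenvalues has an orthonormal basis $(e_k)$ in which $T$ is triangular with diagonal $(\lambda_k)$. The compression of $T$ to the orthogonal complement is Volterra [GK1, Ch. I, §4]. Using new random variables, put
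$$T_1=T+i\sum_k\theta_k\delta_ke_ke_k^*.$$
Then $\operatorname{Re}T_1=G\oplus0$. Almost surely $\operatorname{Im}T_1\in S_p$, and the numbers $\mu_k=\lambda_k+i\theta_k\delta_k$ are distinct and nonzero. They are the nonzero eigenvalues of $T_1$, and
$$f_1(z):=\Delta_{T_1/V}(1/z)=e^{cz}\prod_k(1-z\mu_k)e^{z\lambda_k}.$$
By Lemma 4 and Fatou's lemma, $\mathbb E|f_1(z)|^{-\alpha}\le\Psi(z)^{-\alpha}\le C$.

Put $z_k=1/\mu_k$, $f_{1,k}(z)=f_1(z)/(1-z\mu_k)$ and $c_k=1/(z_kf_{1,k}(z_k))$. The function $f_{1,k}$ is independent of $\theta_k$. So the same estimate, with one factor omitted, gives
$$\mathbb E\big(|c_k|^\alpha\mid\theta_k\big)\le\Big(\frac{|1-z_k\lambda_k|+\delta_k|z_k|}{|z_k|\Psi(z_k)}\Big)^\alpha\le C(1+|\theta_k|)^\alpha\delta_k^\alpha .$$
Let $\mathcal M_t$ denote the mean over the circle $|z|=t$. By Markov's inequality and Fatou's lemma, we can fix a realization with
$$\sum|c_k|^\alpha\le C,\qquad\liminf_{t\to\infty}\mathcal M_t|f_1|^{-\alpha}<\infty .$$

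The function
$$g(z)=\frac1z\Big(\frac1{f_1(z)}-1\Big)-\sum_k\frac{c_k}{1-z\mu_k}$$
is entire. The means $\mathcal M_t|1-z\mu_k|^{-\alpha}$ are bounded uniformly in $k$ and $t$, and they tend to $0$ as $t\to\infty$ for each $k$. So $\liminf_{t\to\infty}\mathcal M_t|g|^\alpha=0$. Since $|g|^\alpha$ is subharmonic, $g=0$.

*Step 4: a rank one correction.* Choose unit vectors $w_k$ with $T_1^*w_k=\overline{\mu_k}w_k$. Put $\gamma_k=|c_k|^{1/2}$. Since $\alpha\le\frac12$, we have $\sum\gamma_k\le C$.

As in Bang's solution of the plank problem [Bg], choose unimodular numbers $\omega_k$ that maximize the norm of $a=\sum\gamma_k\omega_kw_k$. The maximum exists by compactness. Maximality in $\omega_k$ gives $|\langle a,w_k\rangle|\ge\gamma_k$. Put
$$b=\sum_k\overline{c_k/\langle a,w_k\rangle}\;w_k,\qquad V'=T_1-ab^* .$$
Then $\|a\|,\|b\|\le\sum\gamma_k$, and
$$\Delta_{V'/T_1}(1/z)=1+z\langle(I-zT_1)^{-1}a,b\rangle=1+\sum_k\frac{c_kz}{1-z\mu_k}=\frac1{f_1(z)} .$$
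Thus $\Delta_{V'/V}\equiv1$, and $V'$ is Volterra. ∎

## 7. Proof of Theorem A for $0\le p<1$

**Lemma 6.** *Let $G$ be bounded and selfadjoint. Let $R_\pm\ge0$ with $\operatorname{rank}R_+\le3$ and $\operatorname{rank}R_-\le1$, and let $\ell>\|G\|+\|R_+\|+\|R_-\|$. Then $G+R_+-R_-$ is unitarily equivalent to a compression of $G\oplus\operatorname{diag}(\ell,\ell,\ell,-\ell)$ to a subspace of codimension four.*

*Proof.* Put $W=(\ell-G)^{-1/2}(\ell-G-R_+)^{1/2}$. This is an invertible contraction, and $I-WW^*$ has rank at most three. So $I-W^*W=Z^*Z$ for an operator $Z$ with values in $\mathbb C^3$. The isometry $x\mapsto(Wx,Zx)$ has range of codimension three, and it pulls $G\oplus\ell I_3$ back to $G+R_+$. Now apply the same argument to $-(G+R_+)$ and $R_-$. ∎

Necessity in Theorem A follows from Theorems K and B. For sufficiency, let $G$ be selfadjoint with nonzero eigenvalues $(s_k)$ and infinite-dimensional kernel. We have $F_G=\Pi$, so $\sum_{|s_k|>t}s_k\to0$ as $t\to0$.

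A Hermitian matrix of trace zero has zero diagonal in some orthonormal basis, so it is the real part of a nilpotent matrix. This settles the case of a finite sequence. Replacing $G$ by $-G$ if necessary, we may now assume that infinitely many $s_k$ are positive. At least one is negative.

The plan is to divide the small eigenvalues among many summands, each satisfying our hypotheses with universal bounds. The large eigenvalues will supply the four-dimensional blocks needed in Lemma 6.

Let $A=A(p)>1$ be a constant, to be specified in Step 3. Let $\rho>0$ be small and put $\ell=A\rho$.

*Step 1: the large eigenvalues.* Put $S(t)=\sum_{|s_k|>t}|s_k|$ and $n(t)=\#\{|s_k|>t\}$. Distribute the positive eigenvalues cyclically, in decreasing order, among three classes. The negative eigenvalues form a fourth class.

There is $c=c(G)>0$ such that each class contributes at least $cS(t)$ to $S(t)$ for small $t$. This is clear if $S$ is bounded. If $S$ is unbounded, note that the three positive contributions differ by at most $\|G\|$, while the positive and negative totals differ by $o(1)$. Put
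$$r=\lfloor cS(\ell)/(2\ell)\rfloor .$$
Then $r\ge c'/\rho$ for small $\rho$, with $c'>0$ independent of $\rho$.

Consider an eigenvalue $s$ with $|s|>\ell$. The span of its eigenvector and $\lfloor|s|/\ell\rfloor$ kernel vectors contains $\lfloor|s|/\ell\rfloor\ge|s|/(2\ell)$ orthonormal vectors $e$ with $\langle Ge,e\rangle=\ell\operatorname{sgn}s$. We use orthogonal sets of kernel vectors for different eigenvectors. Each class then supplies at least $r$ such vectors.

Hence there is a finite-dimensional reducing subspace $X_0$, spanned by kernel vectors and the eigenvectors with $|s_k|>\rho$, that contains mutually orthogonal subspaces $E_1,\dots,E_r$ on each of which $G$ compresses to $\operatorname{diag}(\ell,\ell,\ell,-\ell)$.

We also need the estimates
$$n(\rho)=o(r),\qquad\sum_{|s_k|>\rho}\log(1+|s_k|/\rho)=o(r)\qquad(\rho\to0).\tag{11}$$
If $S$ is bounded, then $\rho n(\rho)\to0$. Otherwise $\rho n(\rho)=O(1)$ and $S(\ell)\to\infty$. This proves the first estimate. For any fixed $L\ge A$, the sum in (11) is at most
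$$n(\rho)\log(1+L)+\frac{\log(1+L)}{L}\cdot\frac{S(\ell)}\rho .$$
Divide by $r$, let $\rho\to0$, and then let $L\to\infty$. This proves the second estimate.

*Step 2: the small eigenvalues.* Distribute the eigenvalues in $(0,\rho]$ cyclically, in order of decreasing modulus, among $r$ groups. Do the same for those in $[-\rho,0)$. Give each group an infinite-dimensional part of the remaining kernel. This splits $G|_{X_0^\perp}$ into summands $G_i$ acting on spaces $X_i$, $1\le i\le r$.

Let $\nu^\rho$ be the counting function of $G|_{X_0^\perp}$. The function $\xi_i=\nu_{G_i}-\nu^\rho/r$ is supported in $[-\rho,\rho]$, and $|\xi_i|\le1$. By (3), the function
$$\frac1r\Big(\log D(\lambda)-\sum_{|s_k|>\rho}\log(1-s_k/\lambda)\Big)+\int\frac{\xi_i(t)\,dt}{t-\lambda}$$
equals $\log\Pi_{G_i}(1/\lambda)+b_i/\lambda$ for some real $b_i$. In each half-plane, its real part is a difference of positive harmonic functions. By Krein's criterion, $G_i$ is a Cartwright operator and this function is $\log D_{G_i}$.

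Put $u_i(x)=\log|D_{G_i/\rho}(x)|=\log|D_{G_i}(\rho x)|$ and $g_i(x)=\xi_i(\rho x)$. By (11), for small $\rho$ and all $i$,
$$u_i^-(x)\le\frac{u^-(\rho x)}r+\Big(1+\frac14\log^+\frac1{|x|}\Big)+\pi|\mathsf Hg_i(x)|,\qquad|g_i|\le1_{[-1,1]}.\tag{12}$$

*Step 3: universal bounds.* Suppose first that $0<p<1$. By $(C_p)$ and $r\ge c'/\rho$,
$$\big\|(u^-(\rho\,\cdot)/r-1)_+\big\|_\Lambda=\frac1{\rho^pr}\int_r^\infty|\{u^->t\}|^p\,dt\longrightarrow0 .$$
So (12) gives $\|(u_i^--2)_+\|_\Lambda\le C(p)$ for small $\rho$. Apply Propositions 3 and 5 to $G_i/\rho$, which has norm at most one. The extra summand in Proposition 5 is absorbed by $\ker G_i$.

Suppose next that $p=0$. By $(C_0)$, there is $\varepsilon>0$ such that
$$\int e^{\varepsilon u^-(\rho x)}\frac{dx}{\pi(1+x^2)}\le \frac{C(G)}\rho .$$
By Jensen's inequality, the corresponding mean of $\exp\big(8u^-(\rho x)/(3r)\big)$ is at most $(C(G)/\rho)^{8/(3\varepsilon r)}$, which tends to $1$. Now apply Hölder's inequality with exponents $8,8,\frac43$ to the three factors arising from (12), and use (4) with $a=4\pi/9$. For small $\rho$ this bounds $J_3(G_i/\rho)$ by an absolute constant. Apply Proposition 2.

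In both cases, after multiplying by $\rho$, we obtain Volterra operators $V_i$ with $\operatorname{Im}V_i\in S_p$ and
$$\operatorname{Re}V_i=G_i+R_{i,+}-R_{i,-},\qquad\|R_{i,+}\|+\|R_{i,-}\|\le C_1(p)\rho .$$
Here $R_{i,\pm}\ge0$, $\operatorname{rank}R_{i,+}\le3$ and $\operatorname{rank}R_{i,-}\le1$.

The constant $C_1(p)$ does not depend on $A$ or $G$. These affect only how small $\rho$ must be. We take $A=C_1(p)+2$ and then fix $\rho$.

*Step 4: assembly.* By Lemma 6, there is a subspace $Y_i\subset X_i\oplus E_i$ of codimension four on which $G$ compresses to a unitary copy of $\operatorname{Re}V_i$. Regard $V_i$ as acting on $Y_i$. Let $Y_0$ be the orthogonal complement of $Y_1\oplus\dots\oplus Y_r$. It is finite-dimensional.

Write $G=(G_{ij})_{i,j=0}^r$ in this decomposition. The projection onto $Y_i$ differs by a finite rank operator from the projection onto the reducing subspace $X_i$. So the off-diagonal blocks have finite rank.

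Put $G^\flat=0\oplus\operatorname{Re}V_1\oplus\dots\oplus\operatorname{Re}V_r$. Then $G-G^\flat$ has finite rank and trace $\operatorname{tr}G_{00}$. Both $\Pi_G$ and $\Pi_{G^\flat}$ are of Cartwright class, the latter by Theorem K, and $\Delta_{G/G^\flat}$ is of bounded type. By (2), $e^{z\operatorname{tr}G_{00}}$ is of bounded type in the upper half-plane. Since the trace is real, it must be zero. Hence $G_{00}=\operatorname{Re}V_0$ for a nilpotent matrix $V_0$.

Let $V$ be block upper triangular, with diagonal blocks $V_0,\dots,V_r$ and blocks $2G_{ij}$ for $i<j$. Then $V$ is Volterra and $\operatorname{Re}V=G$. Its imaginary part differs from $\bigoplus\operatorname{Im}V_i$ by a finite rank operator, so it lies in $S_p$. Theorem A is proved. ∎

## Appendix. The constant in Matsaev's inequality

For $1<p<\infty$, Matsaev's theorem gives $\|\operatorname{Re}V\|_p\le K_p\|\operatorname{Im}V\|_p$ for Volterra $V$. A long-standing conjecture, recorded in [MS], is that the best constant is $\max(\tan\frac\pi{2p},\cot\frac\pi{2p})$. The inequality with this constant follows from a theorem of Heinävaara and a random substitution like the one above. The deduction is short and may have been noticed by others.

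Heinävaara [H] proved that for Hermitian matrices $G,H$ there is a positive measure $\mu$ on $\mathbb R^2$ with
$$\int f(xa+yb)\,d\mu(a,b)=\int_0^1\operatorname{tr}f\big(t(xG+yH)\big)\frac{1-t}t\,dt$$
for all real $x,y$ and all measurable $f$ with $f(0)=0$ and $f(t)/t$ locally integrable.

Let $W=G+iH$ have purely imaginary spectrum, and let $\theta$ be a standard Cauchy variable. Every polynomial $Q$ satisfies $\mathbb E\log|Q(\theta)|\ge\log|Q(i)|$, with equality if its zeros are real. Take $f(t)=\log|1-t^2|$ and write $w=a+ib$. For $x>0$,
$$\int\log|1-x^2w^2|\,d\mu=\int_0^1\mathbb E\log\big|\det\big(I-t^2x^2(G+\theta H)^2\big)\big|\,\frac{1-t}t\,dt\ge0,$$
because $|\det(I-t^2x^2W^2)|\ge1$. Fubini's theorem applies since $\int_0^1|f(ts)|\frac{dt}t\le C|s|^{1/2}$.

Let $1<p<2$. Integrating against $x^{-p-1}dx$ gives $\int|w|^p\cos p\psi\,d\mu\ge0$, where $\psi\in[0,\frac\pi2]$ is the angle between $w$ and the imaginary axis. Pichorides' inequality [P] states that
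$$\sin^p\psi\le\tan^p\tfrac\pi{2p}\,\cos^p\psi-\beta_p\cos p\psi$$
with $\beta_p>0$. Hence $\int|a|^pd\mu\le\tan^p\frac\pi{2p}\int|b|^pd\mu$, that is, $\|G\|_p\le\tan\frac\pi{2p}\,\|H\|_p$.

For $p>2$, use duality and the identity $\operatorname{tr}VW=0$, where $V$ is strictly upper triangular and $W$ is upper triangular with imaginary diagonal. The case $p=2$ follows from $\operatorname{tr}V^2=0$. Finally, a Volterra operator in $S_p$, $p>1$, is an $S_p$-limit of finite rank nilpotent operators by its triangular representation [GK2]. So the inequality passes from matrices to operators.
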